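\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\lesi}{\lesssim}

\title[Taylor coefficients on the tridisc]{Taylor coefficients of bounded analytic functions on the tridisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A(\D^3)$ be the algebra of functions analytic in the tridisc and continuous on its closure. We obtain two results on the Taylor coefficients of its elements. The first is that every square summable sequence is dominated in modulus by the coefficients of a function in $A(\D^3)$. This extends to three variables a theorem proved by Kislyakov in 1981 for the disc and the bidisc. The second is that any square summable values can be prescribed for the coefficients on a Sidon set, or on a product of three Sidon sets. Both follow from a lifting theorem on tori with a constant independent of the dimension. Its proof involves telescoping and absorption arguments similar to those used for maximal function characterizations of Hardy spaces. As applications we identify the multipliers from $A(\D^3)$ to $\ell^r$ for $0<r<2$ and prove a gap theorem of Paley type for measures on $\T^3$.
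\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec: intro}

This article determines how large the Taylor coefficients of a bounded analytic function of three variables can be.

Write $\Z_+=\{0,1,2,\ldots\}$. The polydisc algebra $A(\D^n)$ consists of the continuous functions on $\T^n$ whose Fourier coefficients vanish outside $\Z_+^n$, and $H^\infty(\D^n)$ is the corresponding subspace of $L^\infty(\T^n)$. The coefficients of such functions are square summable. Each of the following statements says, in its own way, that they obey no better estimate.
\begin{enumerate}[(i)]
\item If $\sum_\alpha|m_\alpha\widehat f(\alpha)|<\infty$ for all $f\in A(\D^n)$, then $m\in\ell^2(\Z_+^n)$.
\item For every $c\in\ell^2(\Z_+^n)$ there is $f\in A(\D^n)$ with $|\widehat f(\alpha)|\ge|c_\alpha|$ for all $\alpha$.
\item For $E=\{1,2,4,8,\ldots\}^n$ and every $c\in\ell^2(E)$ there is $f\in A(\D^n)$ with $\widehat f=c$ on $E$.
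\end{enumerate}
Note that (ii) implies (i).

For $n=1$, statements (i) and (iii) go back to the work of Paley; see \cite{P} and \cite{F}. The analogue of (ii) for $C(\T)$ is the theorem of de Leeuw, Kahane and Katznelson \cite{LKK}, which Nazarov \cite{N} later extended far beyond the trigonometric system. Those arguments do not keep the spectrum inside $\Z_+^n$. In 1981 Kislyakov \cite{K} proved (ii) for $n=1$ and $n=2$. As far as we know, all three statements have remained open for every $n\ge3$.

The difficulty is one of truncation. One has an analytic polynomial which is large only on a small set, and one must approximate it in $L^2$ by a \emph{bounded analytic} function. In one variable this follows from the weak type $(1,1)$ inequality for the Riesz projection, but that inequality cannot be iterated. Kislyakov and Xu \cite{KX} obtained a general truncation theorem on the bidisc, which also gives (iii) for $n=2$. They used a Calder\'on--Zygmund decomposition in one variable and outer functions in the other. No such theorem is available on the tridisc.

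\bigskip

We prove (i), (ii) and (iii) for $n=3$; see Theorems \ref{mainthm1} and \ref{mainthm2}. The method shares two ideas with the work of Bui, Duong and Ly \cite{BDL} on local Hardy spaces.

The first, which originates with Calder\'on \cite{C} and Song and Yan \cite{SY}, is to cut a reproducing formula along the level sets of a nontangential maximal function. Each piece telescopes in the scale variable and is therefore bounded pointwise, while it keeps a linear side condition. In \cite{BDL} the side condition is the cancellation of an atom. Here it is analyticity, so the characteristic functions of tents have to be replaced by analytic functions of bounded variation in the scale (Lemma \ref{lem-stop}).

The second is to localize until the unknown norm reappears with a small factor, and then to absorb it. We localize in frequency. The spectrum is split into boxes, each part is truncated with the unknown best constant, and the parts are made to stop one another. At any given point only a few parts can then be large (Proposition \ref{prop-glue}), and this produces the small factor.

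Some comments on the scope and sources of the proof are in order. Damping by a telescoping product of analytic functions is a device of Jones \cite{J}, and analytic partitions of unity were used by Bourgain \cite{B}. Lemma \ref{lem-reg} is a form of the averaging trick of Drury and M\'ela (see \cite{M}), Lemma \ref{lem-max} is a chaining argument of Kolmogorov type, and the iteration in Section \ref{sec: KKL} is that of \cite{LKK}. The new points are the mutual stopping in Proposition \ref{prop-glue} and the resulting bound for the best constant. We do not obtain a truncation theorem for arbitrary functions on the tridisc, and we do not settle (i)--(iii) for $n\ge4$; see Remark \ref{rem-four}.

Section \ref{sec: main} contains the precise statements, and Section \ref{sec: prelim} the auxiliary lemmas. The lifting theorem is proved in Section \ref{sec: lifting} and transferred to the tridisc in Section \ref{sec: tridisc}. Two applications are given in Section \ref{sec: applications}.

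\bigskip

We put $\N=\{1,2,\ldots\}$. All tori carry normalized Haar measure, and inequalities between vectors are understood coordinatewise. The notation $A\lesi B$ means $A\le CB$, where $C$ depends at most on the degree $d$ in Theorem \ref{mainthm3}.

\section{Statement of main results}\label{sec: main}

\subsection{Coefficients in the tridisc algebra}

Our first result is statement (ii) in three variables.

\begin{thm}\label{mainthm1}
There is an absolute constant $C$ such that for every $c\in\ell^2(\Z_+^3)$ one can find $f\in A(\D^3)$ with
\[
\|f\|_\infty\le C\|c\|_2\qquad\text{and}\qquad|\widehat f(\alpha)|\ge|c_\alpha|\quad\text{for all }\alpha\in\Z_+^3.
\]
\end{thm}

A set $E\subset\Z^n$ is a \emph{Sidon set} if there is a constant $C_E$ such that every unimodular function on $E$ is the restriction of $\widehat\nu$ for a measure $\nu$ on $\T^n$ of norm at most $C_E$. The set $\{1,2,4,\ldots\}$ is an example. See \cite[Section 5.7]{R}.

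\begin{thm}\label{mainthm2}
Let $E\subset\Z_+^3$ be a Sidon set, or a product $E_1\times E_2\times E_3$ of Sidon sets in $\Z_+$. Then for every $c\in\ell^2(E)$ there is $f\in A(\D^3)$ with $\widehat f=c$ on $E$ and $\|f\|_\infty\le C\|c\|_2$, where $C$ depends only on the Sidon constants.
\end{thm}

\subsection{A lifting theorem on tori}

Let $X=\T^N$, with characters $\zeta^\beta$, $\beta\in\Z^N$, and put $|\beta|=|\beta_1|+\cdots+|\beta_N|$. Fix a homomorphism
\[
\xi=(\xi_1,\xi_2,\xi_3):\Z^N\to\Z^3.
\]
The set of \emph{frequencies} of $G\in C(X)$ is
\[
\fr(G)=\{\xi(\beta):\widehat G(\beta)\ne0\}\subset\Z^3.
\]
Since $\widehat{GH}=\widehat G*\widehat H$, we have $\fr(GH)\subset\fr(G)+\fr(H)$.

\begin{defn}
For $d\in\N$ let $\Pi_dG=\sum_{|\beta|=d}\widehat G(\beta)\zeta^\beta$. We set
\[
\A=\{G\in C(X):\fr(G)\subset\N^3\},\qquad\A_d=\Pi_d\A\subset\A,
\]
and equip $\A_d$ with the quotient norm
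\[
\|F\|_{\A_d}=\inf\{\|G\|_\infty:G\in\A,\ \Pi_dG=F\}.
\]
\end{defn}

Clearly $\|F\|_2\le\|F\|_{\A_d}$. Both theorems above will be deduced from the reverse inequality.

\begin{thm}\label{mainthm3}
For each $d\in\N$ there is $C_d$, independent of $N$ and $\xi$, such that
\[
\|F\|_{\A_d}\le C_d\|F\|_2\qquad\text{for all }F\in\A_d.
\]
\end{thm}

\section{Regularization, a maximal estimate, analytic stopping functions and a covering lemma}\label{sec: prelim}

For $i\in\{1,2,3\}$ and $t\in\R$ let $U_t^i$ be the translation operator on $C(X)$ given by $U_t^i\zeta^\beta=e^{\mathrm{i}t\xi_i(\beta)}\zeta^\beta$. For $\kappa\in L^1(\R)$ and $l\in\Z$ put $\kappa_l(t)=2^l\kappa(2^lt)$ and
\[
\kappa_l*_iG=\int_\R\kappa_l(t)\,U_{-t}^iG\,dt.
\]
This operator multiplies $\widehat G(\beta)$ by $\widehat\kappa(2^{-l}\xi_i(\beta))$, and its norm on $C(X)$ is at most $\|\kappa\|_1$.

Fix a Schwartz function $\varphi$ such that $\widehat\varphi$ is even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and zero outside $(-2,2)$. For $l\in\Z$ and $j\in\Z^3$ define
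\[
S_l^iG=\varphi_l*_iG,\qquad S_j=\prod_{i=1}^3S^i_{j_i},\qquad\Delta_j=\prod_{i=1}^3\big(S^i_{j_i}-S^i_{j_i-1}\big).
\]

For $F\in\A_d$ and $Y\subset\Z_+^3$, let $F_Y$ be the sum of those terms $\widehat F(\beta)\zeta^\beta$ for which $(\lfloor\log_2\xi_i(\beta)\rfloor)_{i=1}^3\in Y$. A \emph{box} is a product of three intervals of integers,
\[
Q=\prod_{i=1}^3\{Q_i^-,\ldots,Q_i^+\}\subset\Z_+^3,\qquad\text{and we write}\qquad Q^*=\prod_{i=1}^3\{Q_i^--2,\ldots,Q_i^++2\}.
\]

\begin{defn}
A function $G\in C(X)$ is \emph{adapted} to the box $Q$ if
\[
2^{Q_i^--1}\le\xi_i\le2^{Q_i^++2}\quad\text{on }\fr(G),\qquad i=1,2,3.
\]
\end{defn}

Such a function belongs to $\A$ and satisfies
\begin{equation}\label{eq-ends}
S_l^iG=0\quad\text{for }l\le Q_i^--2,\qquad S_l^iG=G\quad\text{for }l\ge Q_i^++2.
\end{equation}

\subsection{Regularization}

For $0<r<1$ let $P_r$ be the Poisson operator on $X$, so that $P_r\zeta^\beta=r^{|\beta|}\zeta^\beta$. Weissler \cite{W} proved that on the circle $\|P_rf\|_q\le\|f\|_2$ whenever $q\ge2$ and $r^2\le1/(q-1)$. By Minkowski's integral inequality the same holds on $\T^N$. Taking $q=48$ and $r=1/7$ we obtain
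\begin{equation}\label{eq-hyper}
\|G\|_{48}\le[G],\qquad\text{where}\quad[G]:=\Big(\sum_\beta49^{|\beta|}|\widehat G(\beta)|^2\Big)^{1/2}.
\end{equation}

This already gives Theorem \ref{mainthm3} for a single dyadic block.

\begin{lem}\label{lem-point}
If $F\in\A_d$ and $F=F_{\{j\}}$ for some $j\in\Z_+^3$, then $\|F\|_{\A_d}\lesi\|F\|_2$.
\end{lem}

\begin{proof}
If $H=\Pi_dH$, then $\|H\|_{48}\le7^d\|H\|_2$ by \eqref{eq-hyper}, and so $\|H\|_2\lesi\|H\|_1$ by H\"older's inequality. The Hahn--Banach theorem, applied to the functional $H\mapsto\int H\overline F$, gives $G_0\in L^\infty(X)$ with $\Pi_dG_0=F$ and $\|G_0\|_\infty\lesi\|F\|_2$. Let $\psi$ be a Schwartz function with $\widehat\psi=1$ on $[1,2]$ and $\widehat\psi=0$ outside $[1/2,4]$. Then
\[
G=2^d\,\psi_{j_1}*_1\psi_{j_2}*_2\psi_{j_3}*_3P_{1/2}G_0
\]
belongs to $\A$, $\Pi_dG=F$ and $\|G\|_\infty\lesi\|F\|_2$.
\end{proof}

The next lemma shows that a lifting can be given a moderate norm $[\,\cdot\,]$ at little cost in the uniform norm.

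\begin{lem}\label{lem-reg}
Let $Q$ be a box, let $F=F_Q\in\A_d$ and let $K\ge1$. There is $G$ adapted to $Q$ such that $\Pi_dG=F$,
\[
\|G\|_\infty\lesi K^{1/8}\|F\|_{\A_d}\qquad\text{and}\qquad[G]\lesi\|F\|_2+K^{-10}\|F\|_{\A_d}.
\]
\end{lem}

\begin{proof}
Choose $G_0\in\A$ with $\Pi_dG_0=F$ and $\|G_0\|_\infty\le2\|F\|_{\A_d}$. Let $\gamma_1,\ldots,\gamma_{81d+1}$ solve the Vandermonde system
\[
\sum_s\gamma_ss^{-n}=\delta_{n,d},\qquad0\le n\le81d.
\]
Put $\rho=\frac17K^{-1/(8d)}$ and $G_1=\rho^{-d}\sum_s\gamma_sP_{\rho/s}G_0$. Then $G_1\in\A$ and $\|G_1\|_\infty\lesi K^{1/8}\|G_0\|_\infty$. For $|\beta|\le81d$ we have $\widehat G_1(\beta)=\widehat F(\beta)$, and for $|\beta|>81d$,
\[
|\widehat G_1(\beta)|\lesi\rho^{|\beta|-d}|\widehat G_0(\beta)|\lesi7^{-|\beta|}K^{-10}|\widehat G_0(\beta)|.
\]
Hence $[G_1]\lesi\|F\|_2+K^{-10}\|G_0\|_2$. Now take
\[
G=\prod_{i=1}^3\Big(S^i_{Q_i^++1}-S^i_{Q_i^--1}\Big)G_1.
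\]
The multiplier applied here has values in $[0,1]$ and equals $1$ on $\fr(F)$, and $G$ is adapted to $Q$. So $G$ has all the required properties.
\end{proof}

\subsection{A maximal estimate}

We now control the partial sums $S_jG$ by functions which involve no frequencies much larger than $2^{j_i}$. The square roots in (c) are needed for Lemma \ref{lem-stop}.

\begin{lem}\label{lem-max}
Let $G$ be adapted to $Q$, with $[G]<\infty$. There are continuous functions $u_j\ge0$, $j\in Q^*$, such that
\begin{enumerate}[{\rm (a)}]
\item $|\xi_i|\le2^{j_i+6}$ on $\fr(u_j)$ for $i=1,2,3$;
\item $|S_jG|^{48}\lesi\max\{u_{j'}:j'\in Q^*,\ j'\le j\}$ on $X$ for every $j\in Q^*$;
\item $\displaystyle\sum_{j\in Q^*}\Big(\int_Xu_j\Big)^{1/2}\lesi[G]^{24}$.
\end{enumerate}
\end{lem}

\begin{proof}
By homogeneity we may assume that $[G]^2=1/2$. For $l$ in the $i$th side of $Q^*$ put
\[
\sigma_i(l)=\sum_\beta\widehat\varphi\big(2^{-l}\xi_i(\beta)\big)49^{|\beta|}|\widehat G(\beta)|^2.
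\]
This is a nondecreasing function with values in $[0,1/2]$. For an integer $m\ge0$, let $\pi_m^i(l)$ be the least $l'$ in that side with $\lfloor2^m\sigma_i(l')\rfloor=\lfloor2^m\sigma_i(l)\rfloor$. Then
\[
\pi_0^i(l)=Q_i^--2,\qquad\pi^i_{m-1}(\pi^i_m(l))=\pi^i_{m-1}(l)\le\pi^i_m(l)\le l,
\]
and the range $R_m^i$ of $\pi_m^i$ has at most $2^m$ elements.

For $m\ge1$ and $l\in R_m^i$ let $D^i_{m,l}=S^i_l-S^i_{\pi^i_{m-1}(l)}$. Its multiplier has values in $[0,1]$, and therefore
\begin{equation}\label{eq-increment}
[D^i_{m,l}G]^2\le\sigma_i(l)-\sigma_i(\pi^i_{m-1}(l))\le2^{1-m}.
\end{equation}
Choose $m_0\ge1$ so large that $\sigma_i(\pi^i_{m_0}(l))=\sigma_i(l)$ for all $i$ and $l$. Then $S^i_{\pi^i_{m_0}(l)}G=S_l^iG$, and \eqref{eq-ends} gives $S_l^iG=\sum_{m=1}^{m_0}D^i_{m,\pi_m^i(l)}G$.

From now on $m$ runs over $\{1,\ldots,m_0\}^3$. Put $R_m=\prod_iR^i_{m_i}$ and $\pi_m(j)=(\pi^i_{m_i}(j_i))_i$, and for $j\in R_m$ let $G_{m,j}=\prod_iD^i_{m_i,j_i}G$. Combining the three directions, we get
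\begin{equation}\label{eq-chain}
S_jG=\sum_mG_{m,\pi_m(j)},\qquad j\in Q^*.
\end{equation}
By \eqref{eq-hyper} and \eqref{eq-increment},
\begin{equation}\label{eq-Gmj}
\|G_{m,j}\|_{48}\le\min_i\,[D^i_{m_i,j_i}G]\lesi2^{-|m|/6}.
\end{equation}
Define
\[
u_j=\sum_{m:\,j\in R_m}2^{4|m|}|G_{m,j}|^{48}.
\]
On $\fr(G_{m,j})$ we have $0<\xi_i\le2^{j_i+1}$. Since $|G_{m,j}|^{48}=G_{m,j}^{24}\,\overline{G_{m,j}}^{\,24}$, this gives (a). Part (b) follows from \eqref{eq-chain}, because $|G_{m,\pi_m(j)}|\le2^{-|m|/12}u_{\pi_m(j)}^{1/48}$ and $\pi_m(j)\le j$. Finally $R_m$ has at most $2^{|m|}$ elements, so \eqref{eq-Gmj} yields
\[
\sum_{j\in Q^*}\Big(\int_Xu_j\Big)^{1/2}\lesi\sum_m2^{|m|}\,2^{2|m|}\,2^{-4|m|}\lesi1.\qedhere
\]
\end{proof}

\subsection{Analytic stopping functions}

The functions $b_j$ below take the place of the characteristic function of the region above a tent. They are close to $1$ on most of $X$ if the $w_l$ are small on average, and they are small from the first scale at which some $w_l$ is large.

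\begin{lem}\label{lem-stop}
Let $(i,k,i^*)$ be a permutation of $(1,2,3)$ and let $a\in\Z$. Let $w_l\ge0$, $l\in\Z$, be continuous functions, of which only finitely many are nonzero. Assume that $\fr(w_l)$ is a finite set on which $|\xi_i|\le2^{l+10}$ and $|\xi_k|\le2^{a+10}$. Then there are $b_j\in C(X)$, $j\in\Z$, with $|b_j|\le1$ and with $b_j=1$ for all sufficiently negative $j$, such that
\begin{enumerate}[{\rm (a)}]
\item $|\xi_i|\le2^{j-4}$, $|\xi_k|\le2^{a-4}$ and $\xi_{i^*}\ge0$ on $\fr(b_j)$;
\item the function $v=\sum_j|b_j-b_{j+1}|$ satisfies
\[
v\le\sqrt2\qquad\text{and}\qquad\int_Xv\le\sqrt2\sum_l\Big(\int_Xw_l\Big)^{1/2};
\]
\item $|b_l|+\sum_{j\ge l}|b_j-b_{j+1}|\lesi w_l^{-1/2}$ on $X$ for every $l\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p(t)=\pi^{-1}(1+t^2)^{-1}$ and $W_l=p_l*_ip_a*_kw_l$, so that $\int W_l=\int w_l$. We have $w_l=S^i_{l+10}S^k_{a+10}w_l$ and $|\varphi_{10}|\lesi p$. Also $p(t)\le2(1+s^2)p(t-s)$ for all real $s,t$. As $w_l\ge0$, it follows that
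\begin{equation}\label{eq-harnack}
w_l\lesi W_l,\qquad W_l\le2(1+4^ls^2)\,U^i_{-s}W_l,\qquad W_l\le2(1+4^as^2)\,U^k_{-s}W_l.
\end{equation}

Write $W_l$ as the finite sum $\sum_nW_l^{(n)}$, where $\xi_{i^*}=n$ on $\fr(W_l^{(n)})$. For $x\in X$ consider the polynomial
\[
h_x(z)=W_l^{(0)}(x)+2\sum_{n>0}W_l^{(n)}(x)z^n.
\]
We have $\re h_x(e^{\mathrm{i}t})=U_t^{i^*}W_l(x)\ge0$, and $h_x(0)$ is real. Thus either $h_x=0$ or $\re h_x>0$ in the open disc. In both cases the principal square root of $h_x$ lies in the disc algebra and takes values in the sector $|\arg z|\le\pi/4$. Put
\[
g_l(x)=h_x(1)^{1/2},\qquad e_l=\frac1{1+g_l}.
\]
These functions are continuous, and $U_t^{i^*}g_l(x)=h_x(e^{\mathrm{i}t})^{1/2}$. Hence $\xi_{i^*}\ge0$ on $\fr(e_l)$. By the mean value property and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-mean}
\int_X|1-e_l|\le\int_X|g_l|\le\sqrt2\,\re\int_Xg_l=\sqrt2\int_X\big(W_l^{(0)}\big)^{1/2}\le\sqrt2\Big(\int_Xw_l\Big)^{1/2}.
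\end{equation}
Moreover $|e_l|\le|g_l|^{-1}\le W_l^{-1/2}$. Since $|1+g_l|-1\ge|g_l|/\sqrt2$, the values of $e_l$ lie in the closed convex set
\[
\Sigma=\{z\in\mathbb{C}:|1-z|\le\sqrt2\,(1-|z|)\}.
\]

Let $\kappa\ge0$ be a Schwartz function with $\int\kappa=1$ and $\widehat\kappa=0$ outside $[-1,1]$. Define
\[
\theta_l=\kappa_{l-5}*_ie_l,\qquad\Theta_j=\prod_{l\le j}\theta_l,\qquad b_j=\kappa_{a-4}*_k\Theta_j.
\]
The products are finite, because $\theta_l=1$ when $w_l=0$. Part (a) holds since $\sum_{l\le j}2^{l-5}=2^{j-4}$. By convexity $\theta_l$ takes values in $\Sigma$. Thus $|\Theta_j|\le1$ and
\begin{equation}\label{eq-telescope}
|\Theta_j-\Theta_{j+1}|=|\Theta_j|\,|1-\theta_{j+1}|\le\sqrt2\,\big(|\Theta_j|-|\Theta_{j+1}|\big).
\end{equation}
Now $b_j$ is an average of translates of $\Theta_j$, with a weight independent of $j$, and $\int|1-\theta_l|\le\int|1-e_l|$. So (b) follows from \eqref{eq-mean} and \eqref{eq-telescope}.

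For (c), we use \eqref{eq-telescope} and the second inequality in \eqref{eq-harnack} to get
\[
|\Theta_l|+\sum_{j\ge l}|\Theta_j-\Theta_{j+1}|\lesi|\theta_l|\lesi W_l^{-1/2}\int_\R\kappa_{l-5}(s)(1+4^ls^2)^{1/2}\,ds\lesi W_l^{-1/2}.
\]
In the same way, the third inequality in \eqref{eq-harnack} shows that this bound persists after convolution with $\kappa_{a-4}$ in direction $k$. The first inequality in \eqref{eq-harnack} then gives (c).
\end{proof}

\subsection{A covering lemma}

\begin{defn}
For boxes $Q,R$ we write $R\prec_kQ$ if $R_k^+\le Q_k^-$. Two boxes are \emph{separated in direction $k$} if $R\prec_kQ$ or $Q\prec_kR$. A family of boxes is \emph{linked} if any two distinct members are separated in at most one direction.
\end{defn}

A family with one member is linked. Note also that two boxes whose $k$th sides are the same single point are separated in direction $k$.

\begin{lem}\label{lem-cover}
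Let $\mu$ be a finitely supported probability measure on $\Z_+^3$ and let $K\in\N$. There are families $\QQ_0,\ldots,\QQ_4$, each consisting of at most $27K^3$ disjoint boxes, which together cover the support of $\mu$ and satisfy the following.
\begin{enumerate}[{\rm (a)}]
\item The members of $\QQ_0$ are single points.
\item If $1\le s\le4$ and $\CC\subset\QQ_s$ is linked, then $\sum_{Q\in\CC}\mu(Q)^{1/2}\le2K^{-1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu$ be supported in $I^3$, where $I=\{0,\ldots,L\}$, and let $\mu_i$ be its marginals. For $n=1,\ldots,K$ mark the least $l\in I$ with $\mu_i(\{0,\ldots,l\})\ge n/K$. Call the maximal intervals of unmarked points \emph{light}; each has $\mu_i$-measure at most $1/K$. The marked points and the light intervals form a partition $\mathcal J_i$ of $I$ into at most $3K$ intervals. Two boxes with $i$th sides in $\mathcal J_i$ are separated in direction $i$, unless these sides are the same light interval.

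A \emph{cell} is a box whose $i$th side belongs to $\mathcal J_i$ for every $i$. A \emph{column} in direction $s$ is a box whose $s$th side is $I$ and whose other two sides are light. A column is \emph{heavy} if its measure exceeds $K^{-3/2}$. Let $\QQ_0$ consist of the cells with three marked sides. For $s=1,2,3$ let $\QQ_s$ consist of the heavy columns in direction $s$. Let $\QQ_4$ consist of the cells which are not in $\QQ_0$ and lie in no heavy column. Only (b) needs proof.

\textbf{Case 1: $s\in\{1,2,3\}$.} Any two members of $\CC$ share one of their two light sides. Now a set of ordered pairs, any two of which agree in some coordinate, has a constant coordinate. So all members of $\CC$ have one light side in common, and their union has measure at most $1/K$. As they are heavy,
\[
\sum_{Q\in\CC}\mu(Q)^{1/2}\le K^{3/4}\sum_{Q\in\CC}\mu(Q)\le K^{-1/4}.
\]

\textbf{Case 2: $s=4$.} Each cell in $\QQ_4$ has a light side, hence measure at most $1/K$. We may therefore assume that $\CC$ has at least two members. Any two of them share two light sides and differ in the remaining direction. This direction is the same for all pairs, since otherwise two members would differ in two directions. Thus $\CC$ lies in one column, which is not heavy. The Cauchy--Schwarz inequality gives
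\[
\sum_{Q\in\CC}\mu(Q)^{1/2}\le\big(3K\cdot K^{-3/2}\big)^{1/2}\le2K^{-1/4}.\qedhere
\]
\end{proof}

\section{Bounded liftings with three analytic directions}\label{sec: lifting}

In this section we first show how to add functions adapted to different boxes, and then prove Theorem \ref{mainthm3}.

\subsection{Mutual stopping}

\begin{prop}\label{prop-glue}
Let $\QQ$ be a family of at most $M$ boxes. For each $Q\in\QQ$ let $G_Q$ be adapted to $Q$, with $[G_Q]\le h$. Then there is $G\in\A$ such that
\begin{equation}\label{eq-glue2}
\Big\|G-\sum_{Q\in\QQ}G_Q\Big\|_2\lesi M^{-4}h
\end{equation}
and
\begin{equation}\label{eq-glueinfty}
\|G\|_\infty\lesi M^3h+\max_{\CC}\sum_{Q\in\CC}\|G_Q\|_\infty,
\end{equation}
where $\CC$ runs over the linked subfamilies of $\QQ$.
\end{prop}

\begin{proof}
We may assume that $h=1$. Let $u_j^Q$, $j\in Q^*$, be the functions which Lemma \ref{lem-max} associates with $G_Q$.

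\emph{Step 1: The construction.} Fix $Q\in\QQ$. For each of the six ordered pairs $(i,k)$ of distinct directions put
\[
w_l^{i,k}=M^{-48}\sum_{\substack{R\in\QQ\setminus\{Q\}\\R\prec_kQ}}\ \sum_{\substack{j\in R^*\\j_i=l+4}}u_j^R,\qquad l\in\Z.
\]
In this sum $j_k\le R_k^++2\le Q_k^-+2$. By Lemma \ref{lem-max} (a), the hypotheses of Lemma \ref{lem-stop} hold with $a=Q_k^-$. Denote the resulting functions by $b_l^{i,k}$ and $v^{i,k}$. From Lemma \ref{lem-max} (c) and Lemma \ref{lem-stop} (b) we get
\begin{equation}\label{eq-v}
v^{i,k}\le\sqrt2,\qquad\int_Xv^{i,k}\lesi M^{-23}.
\end{equation}
Set
\[
B_l^i=\prod_{k\ne i}b_l^{i,k},\qquad\widetilde G_Q=\sum_{j\in Q^*}B^1_{j_1}B^2_{j_2}B^3_{j_3}\,\Delta_jG_Q.
\]
The functions $w$, $b$, $v$ and $B$ all depend on $Q$. We shall show that $G=\sum_{Q\in\QQ}\widetilde G_Q$ has the stated properties.

\emph{Step 2: Analyticity.} Fix $Q$, $j\in Q^*$ and a direction $i$. On $\fr(\Delta_jG_Q)$ we have
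\[
\xi_i\ge A:=\max\big\{2^{j_i-1},2^{Q_i^--1}\big\}.
\]
The coefficient of $\Delta_jG_Q$ is a product of six factors, to which we apply Lemma \ref{lem-stop} (a). The two factors with first index $i$ have $\xi_i\ge-2^{j_i-4}\ge-A/8$. The two with second index $i$ have $\xi_i\ge-2^{Q_i^--4}\ge-A/8$. The other two have $\xi_i\ge0$. So $\xi_i\ge A/2>0$ on the frequencies of each term, and $\widetilde G_Q\in\A$.

\emph{Step 3: Telescoping.} For $l$ in the $i$th side of $Q^*$ put
\[
\phi_l^i=B_l^i-B_{l+1}^i\quad\text{if }l<Q_i^++2,\qquad\phi_l^i=B_l^i\quad\text{if }l=Q_i^++2.
\]
Summing by parts in each variable and using \eqref{eq-ends} and \eqref{eq-v}, we obtain
\begin{equation}\label{eq-parts}
\widetilde G_Q=\sum_{j\in Q^*}\phi^1_{j_1}\phi^2_{j_2}\phi^3_{j_3}\,S_jG_Q,\qquad\sum_l|\phi_l^i|\le1+2\sqrt2.
\end{equation}
In particular,
\begin{equation}\label{eq-trivial}
\|\widetilde G_Q\|_\infty\lesi\|G_Q\|_\infty.
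\end{equation}
Since $|1-b_l^{i,k}|\le v^{i,k}$, we also have $\sum_l|\phi_l^i-\delta_{l,Q_i^++2}|\le2\sum_{k\ne i}v^{i,k}$. As $S_jG_Q=G_Q$ for the largest $j\in Q^*$, it follows that
\[
|\widetilde G_Q-G_Q|\lesi\max_{j\in Q^*}|S_jG_Q|\sum_{i\ne k}v^{i,k}.
\]
The maximum has $L^4$ norm $\lesi1$ by Lemma \ref{lem-max} (b) and (c), and $\|v^{i,k}\|_4\lesi M^{-23/4}$ by \eqref{eq-v}. Hence $\|\widetilde G_Q-G_Q\|_2\lesi M^{-5}$, which gives \eqref{eq-glue2}.

\emph{Step 4: Boxes which are not active.} Fix $x\in X$ and define
\[
\tau_i(Q)=\min\{j_i:j\in Q^*,\ u_j^Q(x)>M^{96}\},
\]
with $\min\emptyset=\infty$. The three numbers $\tau_i(Q)$ are all finite or all infinite. By Lemma \ref{lem-max} (b),
\begin{equation}\label{eq-before}
|S_jG_Q(x)|\lesi M^2\qquad\text{if }j\in Q^*\text{ and }j_i<\tau_i(Q)\text{ for some }i.
\end{equation}
Call $Q$ \emph{active} if the $\tau_i(Q)$ are finite and there are no $R\in\QQ\setminus\{Q\}$ and $i\ne k$ with
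\begin{equation}\label{eq-stopped}
R\prec_kQ\qquad\text{and}\qquad\tau_i(R)\le\tau_i(Q)+4.
\end{equation}
We claim that
\begin{equation}\label{eq-inactive}
|\widetilde G_Q(x)|\lesi M^2+M^{-24}\|G_Q\|_\infty\qquad\text{if $Q$ is not active.}
\end{equation}

If the $\tau_i(Q)$ are infinite, this follows from \eqref{eq-parts} and \eqref{eq-before}. Otherwise \eqref{eq-stopped} holds for some $R,i,k$. Put $l_0=\tau_i(R)-4$. Then $l_0\le\tau_i(Q)$ and $w^{i,k}_{l_0}(x)>M^{48}$, so Lemma \ref{lem-stop} (c) gives
\[
\sup_{l\ge l_0}|b_l^{i,k}(x)|+\sum_{l\ge l_0}|b_l^{i,k}(x)-b_{l+1}^{i,k}(x)|\lesi M^{-24}.
\]
The other factor of $B_l^i$ has modulus at most $1$ and variation at most $\sqrt2$. Therefore
\[
\sum_{l\ge\tau_i(Q)}|\phi_l^i(x)|\lesi M^{-24}.
\]
In \eqref{eq-parts} we use this bound and $\|S_jG_Q\|_\infty\lesi\|G_Q\|_\infty$ for the terms with $j_i\ge\tau_i(Q)$, and \eqref{eq-before} for the others. This proves \eqref{eq-inactive}.

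\emph{Step 5: The active boxes form a linked family.} Suppose that two distinct active boxes $Q,R$ are separated in two directions. After exchanging their names if necessary, there are two cases.

\textbf{Case 1: $R\prec_kQ$ and $R\prec_iQ$ with $i\ne k$.} Then
\[
\tau_i(R)\le R_i^++2\le Q_i^-+2\le\tau_i(Q)+4,
\]
so $Q$ is not active.

\textbf{Case 2: $R\prec_kQ$ and $Q\prec_{k'}R$ with $k\ne k'$.} Let $i$ be the third direction. If $\tau_i(R)\le\tau_i(Q)$, the pair $(i,k)$ shows that $Q$ is not active. If $\tau_i(Q)\le\tau_i(R)$, the pair $(i,k')$ shows that $R$ is not active.

Both cases are impossible, so the active boxes form a linked family. We now sum \eqref{eq-trivial} over the active boxes and \eqref{eq-inactive} over the others. Since there are at most $M$ boxes and each one-member family is linked, this bounds $|G(x)|$ as required in \eqref{eq-glueinfty}.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm3}}

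We may assume that $\A_d\ne\{0\}$. This space is finite dimensional, so
\[
\Lambda=\sup\{\|F\|_{\A_d}:F\in\A_d,\ \|F\|_2=1\}
\]
satisfies $1\le\Lambda<\infty$. Put $K=\lceil\Lambda^{1/10}\rceil$ and $M=27K^3$.

Let $F\in\A_d$ with $\|F\|_2=1$, and apply Lemma \ref{lem-cover} to the measure $\mu(Y)=\|F_Y\|_2^2$. Split the support of $\mu$ into disjoint sets $Y_0,\ldots,Y_4$ such that $\QQ_s$ covers $Y_s$.

Fix $s$ with $Y_s\ne\emptyset$. For $Q\in\QQ_s$, Lemma \ref{lem-reg} gives $G_Q$ adapted to $Q$ with $\Pi_dG_Q=F_{Q\cap Y_s}$ and
\[
\|G_Q\|_\infty\lesi K^{1/8}\|F_{Q\cap Y_s}\|_{\A_d},\qquad[G_Q]\lesi1+K^{-10}\Lambda\lesi1.
\]
Let $\CC\subset\QQ_s$ be linked. If $s\ge1$, the definition of $\Lambda$ and Lemma \ref{lem-cover} (b) give
\[
\sum_{Q\in\CC}\|G_Q\|_\infty\lesi K^{1/8}\Lambda\sum_{Q\in\CC}\mu(Q)^{1/2}\lesi K^{-1/8}\Lambda.
\]
If $s=0$, then $\CC$ has at most one member, since two points are separated in every direction. In this case the sum is $\lesi K^{1/8}$ by Lemma \ref{lem-point}.

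Proposition \ref{prop-glue} now provides $G\in\A$ with
\[
\|G\|_\infty\lesi K^9+K^{-1/8}\Lambda,\qquad\|F_{Y_s}-\Pi_dG\|_2\lesi K^{-12}.
\]
Since $F_{Y_s}-\Pi_dG\in\A_d$ and $\Lambda^{1/10}\le K\le2\Lambda^{1/10}$, we find that
\[
\|F_{Y_s}\|_{\A_d}\le\|G\|_\infty+\Lambda\|F_{Y_s}-\Pi_dG\|_2\lesi K^9+K^{-1/8}\Lambda\lesi\Lambda^{79/80}.
\]
Summing over $s$ and taking the supremum over $F$ gives $\Lambda\lesi\Lambda^{79/80}$. As $\Lambda$ is finite, $\Lambda\lesi1$. \qed

\begin{rem}\label{rem-four}
The number of directions enters in Step 5. A stopping function uses one direction as time, has low frequency in a second, and is analytic in the third. With four directions, one box may precede another in two directions and follow it in the other two. To stop either box one would need a function analytic in two directions at once, which Lemma \ref{lem-stop} does not provide.
\end{rem}

\section{Coefficient theorems for the tridisc algebra}\label{sec: tridisc}

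We now pass from $X$ to $\T^3$. Let $\iota:\T^3\to X$ be the homomorphism with $\iota(z)^\beta=z^{\xi(\beta)}$, and let $\mathbf 1=(1,1,1)$. For $G\in\A$ and $\omega\in X$ define
\[
G^\omega(z)=(z_1z_2z_3)^{-1}G(\omega\,\iota(z)),\qquad z\in\T^3.
\]
By Fubini's theorem,
\begin{equation}\label{eq-transfer}
\int_X\omega^{-\beta}\,\widehat{G^\omega}(\alpha)\,d\omega=
\begin{cases}\widehat G(\beta)&\text{if }\xi(\beta)=\alpha+\mathbf 1,\\0&\text{otherwise.}\end{cases}
\end{equation}
The function $\omega\mapsto\widehat{G^\omega}(\alpha)$ is continuous, so by \eqref{eq-transfer} it vanishes identically when $\alpha\notin\Z_+^3$. Thus $G^\omega\in A(\D^3)$ for every $\omega$, and $\|G^\omega\|_\infty\le\|G\|_\infty$.

\subsection{Proof of Theorem \ref{mainthm1}}\label{sec: KKL}

We begin with an approximate version.

\begin{lem}\label{lem-approx}
Let $c\in\ell^2(\Z_+^3)$ and $0<\epsilon<1$. There are unimodular numbers $\omega_\alpha$ and $g\in A(\D^3)$ such that
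\[
\|g\|_\infty\lesi\epsilon^{-1}\|c\|_2,\qquad\big\|\widehat g-(\omega_\alpha c_\alpha)_\alpha\big\|_2\le\epsilon\|c\|_2.
\]
\end{lem}

\begin{proof}
Assume $\|c\|_2=1$, and choose a finite set $E$ outside which $c$ has norm at most $\epsilon/2$. Let $X=\T^E$, give the coordinate $\zeta_\alpha$ the frequency $\alpha+\mathbf 1$, and put $F=\sum_{\alpha\in E}c_\alpha\zeta_\alpha\in\A_1$. By Theorem \ref{mainthm3} there is $H\in\A$ with $\Pi_1H=F$ and $\|H\|_\infty\le2C_1$.

Let $\rho=\epsilon/(4C_1)$ and $G=\rho^{-1}P_\rho H$. Then $\|G\|_\infty\lesi\epsilon^{-1}$. Since $\widehat H(0)=0$, we have $\|G-F\|_2\le\rho\|H\|_2\le\epsilon/2$. The mean of $\|G^\omega-F^\omega\|_2^2$ over $\omega\in X$ equals $\|G-F\|_2^2$, so there is $\omega$ with $\|G^\omega-F^\omega\|_2\le\epsilon/2$. As $F^\omega(z)=\sum_{\alpha\in E}\omega_\alpha c_\alpha z^\alpha$, we may take $g=G^\omega$, with $\omega_\alpha=1$ for $\alpha\notin E$.
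\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm1}]
Assume that $c\ge0$ and $\|c\|_2=1$. We construct $f_n\in A(\D^3)$ inductively, starting with $f_0=0$. Given $f_n$, put
\[
E_n=\{\alpha:|\widehat f_n(\alpha)|<(1+2^{-n})c_\alpha\},\qquad\delta_n=\|c\chi_{E_n}\|_2.
\]
Thus $\delta_0=1$. Apply Lemma \ref{lem-approx} to $4c\chi_{E_n}$ with $\epsilon=2^{-n-5}$. We get $g_n\in A(\D^3)$ and a unimodular sequence $\omega$ such that
\[
\|g_n\|_\infty\lesi2^n\delta_n,\qquad\widehat g_n=4\omega c\chi_{E_n}+r_n,\qquad\|r_n\|_2\le2^{-n-3}\delta_n.
\]
Let $f_{n+1}=f_n+g_n$. We have
\[
|\widehat f_n+4\omega c\chi_{E_n}|\ge(1+2^{-n})c\qquad\text{on }\Z_+^3.
\]
Indeed, this holds off $E_n$ by definition, and on $E_n$ the left side is at least $4c-2c$. Consequently $|r_n|>2^{-n-1}c$ on $E_{n+1}$, and
\[
\delta_{n+1}\le2^{n+1}\|r_n\|_2\le\delta_n/4.
\]
So $\delta_n\le4^{-n}$ and $\|g_n\|_\infty\lesi2^{-n}$. Hence $f_n$ converges uniformly to some $f\in A(\D^3)$ with $\|f\|_\infty\lesi1$. If $c_\alpha>0$, then $\alpha\notin E_n$ as soon as $\delta_n<c_\alpha$, and therefore $|\widehat f(\alpha)|\ge c_\alpha$.
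\end{proof}

\subsection{Proof of Theorem \ref{mainthm2}}

Let $\|c\|_2=1$. We first interpolate on a finite set $E'\subset E$.

If $E$ is a Sidon set, take $X=\T^{E'}$ with frequencies as in Lemma \ref{lem-approx}, and put $d=1$ and $\zeta^{\beta(\alpha)}=\zeta_\alpha$. In the product case let $E'=E_1'\times E_2'\times E_3'$ and $X=\T^{E_1'}\times\T^{E_2'}\times\T^{E_3'}$. Give the coordinate $\zeta_{i,n}$, $n\in E_i'$, the frequency whose $i$th entry is $n+1$ and whose other entries are zero. Put $d=3$ and $\zeta^{\beta(\alpha)}=\zeta_{1,\alpha_1}\zeta_{2,\alpha_2}\zeta_{3,\alpha_3}$.

In both cases $\xi(\beta(\alpha))=\alpha+\mathbf 1$. Moreover, for every $\omega\in X$ there is a measure $\nu_\omega$ on $\T^3$ with $\widehat\nu_\omega(\alpha)=\omega^{-\beta(\alpha)}$ on $E'$ and with norm bounded in terms of the Sidon constants. In the second case $\nu_\omega$ is a product of three measures.

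Theorem \ref{mainthm3}, applied to $\sum_{\alpha\in E'}c_\alpha\zeta^{\beta(\alpha)}$, gives $G\in\A$ with $\|G\|_\infty\lesi1$ and $\widehat G(\beta(\alpha))=c_\alpha$ on $E'$. For a suitable $C$ depending only on the Sidon constants, the coefficients of $\nu_\omega*G^\omega$ on $E'$ form a point of the compact convex set
\[
\mathcal K=\big\{\widehat f\,|_{E'}:f\in H^\infty(\D^3),\ \|f\|_\infty\le C\big\}.
\]
This point is $(\omega^{-\beta(\alpha)}\widehat{G^\omega}(\alpha))_{\alpha\in E'}$. It depends continuously on $\omega$, and by \eqref{eq-transfer} its mean is $c|_{E'}$. Hence $c|_{E'}\in\mathcal K$.

Letting $E'$ increase to $E$ and taking a weak-star limit, we obtain $f\in H^\infty(\D^3)$ with $\|f\|_\infty\le C$ and $\widehat f=c$ on $E$. A suitable Fej\'er mean $f_1$ of $f$ lies in $A(\D^3)$ and satisfies $\|f_1\|_\infty\le C$ and $\|c-\widehat f_1\|_{\ell^2(E)}\le1/2$. Repeating the argument for the remainder and summing the resulting series, we get an interpolating function in $A(\D^3)$ of norm at most $2C$. \qed

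\section{Some applications}\label{sec: applications}

\subsection{Coefficient multipliers}

The case $r=1$ of the following result is statement (i) of the introduction for $n=3$.

\begin{thm}
Let $0<r<2$. A sequence $m$ on $\Z_+^3$ satisfies $m\widehat f\in\ell^r$ for all $f\in A(\D^3)$ if and only if $m\in\ell^{2r/(2-r)}$.
\end{thm}

\begin{proof}
Sufficiency follows from H\"older's inequality. Conversely, if $m$ has the stated property, then Theorem \ref{mainthm1} shows that $mc\in\ell^r$ for every $c\in\ell^2$. So $|m|^r$ is summable against every element of $\ell^{2/r}$, and hence belongs to $\ell^{2/(2-r)}$.
\end{proof}

\subsection{A gap theorem for measures}

In the next result nothing is assumed about the coefficients outside the positive octant. It applies, for instance, to $E=\{1,2,4,\ldots\}^3$.

\begin{thm}
Let $E$ and $C$ be as in Theorem \ref{mainthm2}. If $\nu$ is a complex measure on $\T^3$ with $\widehat\nu=0$ on $\Z_+^3\setminus E$, then
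\[
\Big(\sum_{\alpha\in E}|\widehat\nu(\alpha)|^2\Big)^{1/2}\le C\|\nu\|.
\]
\end{thm}

\begin{proof}
Let $E'\subset E$ be finite, and let $f$ be the function given by Theorem \ref{mainthm2} for $c=\widehat\nu\chi_{E'}$. The product $\widehat f\,\overline{\widehat\nu}$ vanishes outside $E'$. Since the Fej\'er means of $f$ converge uniformly,
\[
\|c\|_2^2=\int_{\T^3}f\,d\overline\nu\le C\|c\|_2\|\nu\|.
\]
It remains to let $E'$ increase to $E$.
\end{proof}

\end{document}
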